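\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\GSp}{GSp}
\newcommand{\wotimes}{\widehat{\otimes}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\ttMod}{\mathsf{Mod}}
\newenvironment{pf}{\par\noindent{\bf Proof.}}{\ \hfill$\Box$\par\medskip}

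\begin{document}

\title[The Levi problem and descent]{The Levi problem and descent in non-Archimedean Banach algebraic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Levi problem for good adic spaces over a non-Archimedean field, with no finiteness hypotheses. A quasi-compact good space is affine if and only if continuous plurisubharmonic functions separate its Berkovich points. An arbitrary good space is Stein if and only if it has in addition a plurisubharmonic exhaustion. On a good affine space, Theorems A and B hold for quasi-coherent sheaves of arbitrary Banach modules. It follows that the quasi-coherent modules of Ben-Bassat and Kremnizer, projective Banach modules and affine morphisms are all local for the Berkovich topology, although none of them is local for the G-topology. Plurisubharmonic functions are unchanged by tilting. Using this, we show that a sheafy Banach algebra over a perfectoid field is perfectoid as soon as it is so locally on its Berkovich spectrum, which is the Berkovich form of a conjecture of Scholze. As an application, the preimage of every affinoid open set under the Hodge--Tate period map of the Siegel variety is affinoid perfectoid.
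\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ben-Bassat and Kremnizer \cite{BK} treat non-Archimedean analytic geometry as a kind of algebraic geometry. Its rings are Banach algebras, and its quasi-coherent sheaves are the Banach modules transversal to localization, which they call RR-quasi-coherent. Ordinary algebraic geometry rests on the fact that modules, affine morphisms and the usual properties of rings are local. For Banach algebras with the G-topology, each of these principles fails. An example of Gabber \cite[\S2.1]{Co} shows that a sheaf glued from modules on an affinoid can have higher cohomology, and the same happens for locally projective Banach sheaves \cite[\S2.5]{BP}. A morphism which is affinoid over the members of a cover can have a non-Stein preimage over an affinoid \cite[Example 9.1.2]{SW}. These two phenomena are the main obstacles met by the underived theories of Xia \cite{Xi} and Dine \cite{Di}. Finally, Scholze conjectured that a Banach algebra with a rational cover by perfectoid algebras is perfectoid \cite[Conjecture 2.16]{S2}. Buzzard and Verberkmoes \cite{BV} found a counterexample which is not sheafy, proved the conjecture for stably uniform algebras of characteristic $p$, and left the stably uniform case in characteristic zero as a question.

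In this article we show that all three principles hold for sheafy Banach algebras when the G-topology is replaced by the topology of the Berkovich space. We deduce them from one geometric criterion for a space to be affine. Let $X$ be an adic space over a non-trivially valued non-Archimedean field $k$, and let $\pi:X\to[X]$ be the projection to its Berkovich space of rank one points. An open set $U\subset X$ is a \emph{wide neighborhood} of $x\in[X]$ if it contains the preimage of a neighborhood of $x$. The space is \emph{good} if it is quasi-separated, $[X]$ is Hausdorff, and every point of $[X]$ has an affinoid wide neighborhood. It is \emph{affine} if $A=\mO(X)$ is a sheafy Banach algebra, $[X]=\mM(A)$, and the functions on rational subsets are the rational localizations of $A$. Thus an affine space can differ from an affinoid one only by points of higher rank. Theorem \ref{thm:Levi} says that for a quasi-compact good space the following are equivalent:
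\begin{enumerate}
\item $X$ is affine;
\item analytic functions separate the points of $[X]$;
\item continuous plurisubharmonic functions separate the points of $[X]$.
\end{enumerate}
On such a space every sheaf of Banach modules which is acyclic on wide neighborhoods is acyclic (Theorem \ref{thm:B}). Without quasi-compactness, $X$ is Stein exactly when (3) holds and there is a plurisubharmonic exhaustion (Theorem \ref{thm:Stein}). This is the analogue of the solution of the complex Levi problem by Grauert \cite{Gr1} and Narasimhan \cite{Na}. Our spaces may be singular, non-Noetherian or infinite dimensional, and they may have boundary.

The three locality statements follow. Theorems \ref{thm:descent} and \ref{thm:RR} extend Kiehl's theorem \cite{Ki} from finite modules to Banach modules. They show that RR-quasi-coherent modules form a stack on the Berkovich space, and that projectivity is a local property. Theorem \ref{thm:morphisms} shows that affine morphisms are local on the target. Corollary \ref{cor:perfectoid} proves Scholze's conjecture for sheafy algebras and covers by wide neighborhoods, in every characteristic. It is here that condition (3) is needed. If $\Spa(A,A^+)$ is a perfectoid space, there is no evident way to produce a non-constant function on its tilt. The tilt does have the same plurisubharmonic functions, and this forces it to be affine. Corollary \ref{cor:HT} applies this to the Hodge--Tate period map, which was shown in \cite{S3} to be affinoid over a particular cover of the flag variety.

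The earlier criteria known to us concern spaces of finite type and begin with a supply of analytic functions. Liu \cite{Li} characterized compact Stein spaces by holomorphic separability together with acyclicity of $\mO$. Maculan and Poineau \cite{MP} extended this to non-compact spaces and removed the acyclicity hypothesis for spaces without boundary. Biesbrouck \cite{Bi} described the algebras which occur. Theorem \ref{thm:B} removes the acyclicity hypothesis from Liu's criterion for all good spaces. For Banach sheaves admitting suitable integral models, acyclicity results appear in \cite[Appendix A]{AIP} and \cite[\S2.5]{BP}; in complex geometry there is Leiterer's theorem \cite{Le}. Our plurisubharmonic functions are the local uniform limits of Fubini--Study functions, in the spirit of \cite{CD,BE,GJR}.

The proof adapts two ideas of Grauert. One is the method of enlarging a domain by small bumps \cite{Gr1,AG}. The other is to study all powers of a line bundle together, as functions on a disc bundle \cite{Gr2}. We attach to a Banach sheaf $\mF$ and a weight $\psi$ the sheaf of sequences of sections of $\mF$ growing more slowly than $e^{n\psi}$. Bumping shows that any cohomology class can be represented with the weight $\psi-1$. In complex analysis the next step uses compact operators, which are not available here. Instead, the gain of $e^{-n}$ makes a successive approximation converge for large $n$.

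\section{Banach modules and Banach sheaves on adic spaces}

Fix a complete non-Archimedean field $k$ and $\varpi\in k$ with $0<|\varpi|<1$. Banach spaces are ultrametric and over $k$, Banach algebras are commutative and unital, and adic spaces are over $\Spa(k,k^\circ)$. For a Banach space $E$ and $r>0$, let $E\{T/r\}$ be the space of series $\sum e_nT^n$ with $\|e_n\|r^n\to0$, and put
\[
E\{T_0,\dots,T_s\}^\dagger=\Big\{\sum e_\alpha T^\alpha \ \Big|\ \limsup_{|\alpha|\to\infty}\|e_\alpha\|^{1/|\alpha|}<1\Big\}.
\]

\begin{rem}\label{rem:exact}
By the open mapping theorem, the cocycles of a given degree in an exact complex of Banach spaces have preimages whose norms are larger by at most a constant factor. Hence the functors sending $E$ to $E\{T/r\}$, $E\{T_0,\dots,T_s\}^\dagger$, $c_0(I,E)$ and $\ell^\infty(I,E)$ preserve exactness.
\end{rem}

\subsection{Good spaces}
Every point $y$ of an adic space $X$ has a unique generalization $\pi(y)$ of rank one. We write $[X]$ for the set of rank one points, with the quotient topology from $\pi:X\to[X]$. Then $[\Spa(A,A^+)]$ is the Berkovich spectrum $\mM(A)$, and $[X]$ is compact Hausdorff whenever $X$ is quasi-compact and quasi-separated \cite[Chapter 0, \S2.3]{FK}. A weak inequality $|f|\le|g|$ at $y$ implies the same at $\pi(y)$. A strict inequality at $\pi(y)$ implies the same at $y$.

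\begin{defn}
For $U\subset X$ open, let $\intr U$ be the largest open subset $\Omega\subset[X]$ with $\pi^{-1}(\Omega)\subset U$. We call $U$ a \emph{wide neighborhood} of the points of $\intr U$. The space $X$ is \emph{good} if it is quasi-separated, $[X]$ is Hausdorff, and every point of $[X]$ has an affinoid wide neighborhood. An \emph{atlas} of a quasi-compact good space is a finite family of affinoid opens $U_i$ such that the sets $\intr U_i$ cover $[X]$ and each $U_i\cap U_j$ is rational in $U_i$.
\end{defn}

Affinoid spaces are good, and so are the adic spaces of good Hausdorff strictly $k$-analytic spaces in the sense of Berkovich. If $X$ is good and $V\subset X$ is a quasi-compact open, we identify $[V]$ with a compact subset of $[X]$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:top}
Let $X$ be good and let $U$ be an affinoid wide neighborhood of $x\in[X]$.
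\begin{enumerate}
\item For every open $\Omega\ni x$ there is a wide neighborhood $V$ of $x$, rational in $U$, with $[V]\subset\Omega$.
\item For every affinoid open $S$ containing $x$ there is a set $V$, rational in both $U$ and $S$, which is a wide neighborhood of $x$ in the space $S$.
\item If $X$ is quasi-compact and an affinoid wide neighborhood of each point is given, then $X$ has an atlas each member of which is rational in one of them.
\end{enumerate}
\end{lem}

\subsection{Banach sheaves}
Let $N$ be a Banach module over a Banach algebra $B$ and let $f\in B$. We write $N\{f\}$, $N\{f^{-1}\}$ and $N\{f,f^{-1}\}$ for the completed tensor products of $N$ with the corresponding rational localizations of $B$. The first two are the quotients of $N\{T\}$ by the closures of the images of $T-f$ and $1-fT$.

\begin{defn}
A Banach module $M$ over a Banach algebra $A$ is \emph{sheafy} if $\widetilde M:V\mapsto M\wotimes_A\mO(V)$ is a sheaf on the rational subsets of $\Spa(A,A^+)$. The algebra $A$ is sheafy if it is so as a module.
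\end{defn}

Tate's reduction \cite[Proposition 2.4.21]{KL} states that a presheaf on rational subsets is a sheaf, with no higher cohomology on any rational subset, provided that its augmented \v{C}ech complex is exact for every cover of a rational subset by two sets $\{|f|\le1\}$ and $\{|f|\ge1\}$. The map $N\{f\}\oplus N\{f^{-1}\}\to N\{f,f^{-1}\}$ is always surjective, as one sees by splitting a Laurent series. So sheafiness does not depend on $A^+$, and if $M$ is sheafy then $\widetilde M$ has no higher cohomology on rational subsets.

\begin{lem}\label{lem:Koszul}
Let $N$ be a sheafy $B$-module and $f\in B$. The following sequences are exact:
\[
0\to N\{T\}\xrightarrow{T-f}N\{T\}\to N\{f\}\to0,\qquad
0\to N\{T\}\xrightarrow{1-fT}N\{T\}\to N\{f^{-1}\}\to0 .
\]
\end{lem}
\begin{pf}
We must show that both operators are bounded below. Since $N$ is a closed subspace of $N\{f\}\oplus N\{f^{-1}\}$, we may replace $N$ by one of these two modules. After passing to an equivalent norm, $h=f$ or $h=f^{-1}$ then acts with norm at most one. Looking at the last, respectively the first, coefficient of maximal norm shows that $T-h$ and $1-hT$ are isometries of $N\{T\}$ into itself. This settles the case $h=f$. If $h=f^{-1}$, use $T-f=-f(1-hT)$ and $1-fT=-f(T-h)$.
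\end{pf}

\begin{defn}
A \emph{Banach sheaf} on a good space $X$ is a sheaf $\mF$ of $\mO_X$-modules together with a Banach $\mO(V)$-module structure on $\mF(V)$ for each quasi-compact open $V$, such that the restriction maps are bounded. Let $U$ be an affinoid open.
\begin{enumerate}
\item $\mF$ is \emph{acyclic on} $U$ if $H^q(V,\mF)=0$ for all $q>0$ and all rational $V\subset U$.
\item $\mF$ is \emph{a module on} $U$ if $\mF(U)\wotimes_{\mO(U)}\mO(V)\to\mF(V)$ is an isomorphism for all rational $V\subset U$.
\end{enumerate}
We call $\mF$ \emph{locally acyclic}, respectively \emph{quasi-coherent}, if every point of $[X]$ has an affinoid wide neighborhood satisfying (1), respectively (2).
\end{defn}

Condition (2) implies condition (1), by Tate's reduction. The structure sheaf is quasi-coherent, as are coherent sheaves on good rigid spaces. The quasi-coherent sheaves of \cite{Di} are defined using condition (2) without the requirement of wideness. By Lemma \ref{lem:top}(2), both of our properties are preserved by restriction to a good open subspace.

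We use two further facts repeatedly. First, if $V=\bigcup V_j$ is a finite cover by quasi-compact opens, then $\|\cdot\|_V$ is equivalent to $\max_j\|\cdot\|_{V_j}$, by the open mapping theorem. Second, by the criteria of Leray and Cartan, condition (1) is equivalent to exactness of the augmented \v{C}ech complexes of all finite rational covers of rational subsets. It is therefore preserved by the functors of Remark \ref{rem:exact}.

\section{Plurisubharmonic functions and weighted sheaves}

\begin{defn}
A \emph{Fubini--Study function} on an adic space $U$ is a function on $[U]$ of the form
\[
\tfrac1d\log\max(|g_0|,\dots,|g_s|),
\]
where $d\ge1$ and the $g_j\in\mO(U)$ have no common zero. A function is \emph{approximable on} $U$ if its restriction to $[U]$ is a uniform limit of such functions. If $X$ is good, a continuous function $\psi:[X]\to\mathbb R$ is \emph{plurisubharmonic} if every point has an affinoid wide neighborhood on which $\psi$ is approximable. We write $\PSH(X)$ for the set of these functions.
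\end{defn}

Fubini--Study functions are stable under sums, maxima and positive rational multiples, and the constant ones are dense in $\mathbb R$. So the approximable functions on a quasi-compact $U$ form a convex cone which contains the constants and is stable under maxima, and so does $\PSH(X)$. By Lemma \ref{lem:top}(1), plurisubharmonic functions pull back along morphisms of good spaces. We say that $\mO(X)$ separates the points of $[X]$ if the functions $|f|$, $f\in\mO(X)$, do. In that case the Fubini--Study functions $\log\max(|f|,|\varpi^n|)$ separate points as well.

\begin{lem}\label{lem:SW}
Let $C$ be a compact Hausdorff space. Let $P$ be a convex cone of continuous functions on $C$ which contains the constants, is stable under maxima and separates points.
\begin{enumerate}
\item $P-P$ is a vector lattice. For finitely many $\theta_i\in P-P$ there is $\varphi\in P$ with $\varphi\le0$ and $\varphi+\theta_i\in P$ for all $i$.
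\item If $K\subset\Omega\subset C$ with $K$ compact and $\Omega$ open, there is $\theta\in P-P$ with $0\le\theta\le1$ which equals $1$ on $K$ and has compact support in $\Omega$.
\end{enumerate}
\end{lem}
\begin{pf}
We have $\max(a-b,a'-b')=\max(a+b',a'+b)-(b+b')$. If $\theta_i=a_i-b_i$ with $a_i,b_i\in P$, take for $\varphi$ the sum of the $b_i$ minus a large constant. This proves (1). By the lattice form of the Stone--Weierstrass theorem, $P-P$ is dense in the continuous functions. Approximate a function which is $2$ on $K$ and $-1$ outside a compact subset of $\Omega$, and truncate at $0$ and $1$.
\end{pf}

Let $\mF$ be a Banach sheaf on a good space $X$. For a sequence $m=(m_n)_{n\ge0}$ of sections over a quasi-compact open $V$ and a point $y\in V$, put
\[
\gamma_V(m)=\limsup_{n\to\infty}\tfrac1n\log\|m_n\|_V,\qquad \gamma_y(m)=\inf_{y\in W\subset V}\gamma_W(m),
\]
where $W$ runs over quasi-compact opens. These quantities lie in $[-\infty,\infty]$ and do not change if the norms are replaced by equivalent ones.

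\begin{defn}
For a continuous function $\psi:[X]\to\mathbb R$, let $\mF_\psi$ be the subsheaf of $\mF^{\mathbb N}$ consisting of the sequences $m$ such that $\gamma_y(m)<\psi(\pi(y))$ at every point $y$ of their domain.
\end{defn}

One may think of $\sum m_nz^n$ as an overconvergent section on the disc bundle $\{|z|\le e^{-\psi}\}$. If $\psi\le\psi'$ then $\mF_\psi\subset\mF_{\psi'}$.

\begin{lem}\label{lem:growth}
Let $V$ be a quasi-compact open.
\begin{enumerate}
\item The function $y\mapsto\gamma_y(m)$ is upper semicontinuous, and $\gamma_V(m)<c$ if and only if $\gamma_y(m)<c$ for all $y\in V$.
\item For $g\in\mO(V)$ we have $\gamma_y((g^n))=\log|g(\pi(y))|$. If $g$ is a unit, multiplication by $(g^n)$ is an isomorphism $\mF_0\to\mF_{\log|g|}$ over $V$.
\item If $(s_n)\in\mO_\psi(V)$, then $|s_n|<e^{n\psi}$ on $[V]$ for all large $n$.
\item If continuous functions $\psi_l$ increase to $\psi$, then $H^q(V,\mF_\psi)=\varinjlim_l H^q(V,\mF_{\psi_l})$ for all $q\ge0$.
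\end{enumerate}
\end{lem}
\begin{pf}
Semicontinuity is clear, and $\gamma_V=\max_j\gamma_{V_j}$ for a finite cover. This gives (1). For affinoid $W$ the spectral radius formula \cite[Theorem 1.3.1]{Ber} gives $\gamma_W((g^n))=\log\max_{[W]}|g|$, and the first assertion of (2) follows by shrinking $W$. For the second, apply $\gamma_y((a_nm_n))\le\gamma_y((a_n))+\gamma_y(m)$ with $a_n=g^{\pm n}$. For (3), cover $V$ by finitely many affinoids $W$ with $\gamma_W((s_n))<\min_{[W]}\psi$. By semicontinuity $\mF_\psi=\varinjlim\mF_{\psi_l}$, and cohomology on a spectral space commutes with filtered colimits. This is (4).
\end{pf}

\begin{prop}\label{prop:local}
Let $U$ be an affinoid open. If $\mF$ is acyclic on $U$ and $\psi$ is approximable on $U$, then $H^q(U,\mF_\psi)=0$ for all $q>0$.
\end{prop}
\begin{pf}
There are Fubini--Study functions $\psi_l$ on $U$ with $\psi-2^{-l}\le\psi_l\le\psi-2^{-l-1}$. By Lemma \ref{lem:growth}(4) we may assume that $\psi=\frac1d\log\max_j|g_j|$, where $g_0,\dots,g_s$ generate the unit ideal of $A=\mO(U)$. Splitting a sequence according to the residue class of $n$ modulo $d$ gives $\mF_\psi\cong(\mF_{d\psi})^d$. So we may assume $d=1$.

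The sheaf $\mG(V)=\mF(V)\{T_0,\dots,T_s\}^\dagger$ has no higher cohomology on $U$. Let $L$ be the $A$-module of linear forms $\sum a_jT_j$ with $\sum a_jg_j=0$. It is projective of rank $s$ and acts on $\mG$ by multiplication. We claim that the Koszul complex
\begin{equation}\label{eqn:Koszul}
0\to\textstyle\bigwedge^sL\otimes_A\mG\to\cdots\to L\otimes_A\mG\to\mG\xrightarrow{\ e\ }\mF_\psi\to0
\end{equation}
is an exact sequence of sheaves, where $e$ sends $\sum m_\alpha T^\alpha$ to the sequence with $n$-th term $\sum_{|\alpha|=n}g^\alpha m_\alpha$.

Both the claim and the fact that $e$ takes values in $\mF_\psi$ can be checked on quasi-compact opens $V$ on which one $g_j$ satisfies $|g_i|\le|g_j|$ for all $i$. There $g_j$ is a unit, $\psi=\log|g_j|$, and the elements $h_i=g_i/g_j$ are power-bounded. The module $L\otimes_A\mO(V)$ has the basis $T_i-h_iT_j$, $i\ne j$. The substitution $T_i\mapsto T_i-h_iT_j$ for $i\neq j$, $T_j\mapsto T_j$, and its inverse preserve degrees. They are bounded independently of the degree, because the subring generated by the $h_i$ is bounded. So the substitution is an automorphism of $\mG(V)$. It identifies our complex with the Koszul complex of the variables $T_i$, $i\ne j$, which resolves $\mF(V)\{T_j\}^\dagger$. By Lemma \ref{lem:growth}(1) the latter is $\mF_0(V)$. On it $e$ induces multiplication by $(g_j^n)$, which is an isomorphism onto $\mF_\psi(V)$ by Lemma \ref{lem:growth}(2). This proves the claim.

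Each sheaf $\bigwedge^pL\otimes_A\mG$ is a direct summand of a finite sum of copies of $\mG$. Thus \eqref{eqn:Koszul} is a finite left resolution of $\mF_\psi$ by sheaves without higher cohomology, and dimension shifting finishes the proof.
\end{pf}

The following lemma is the step which requires wide neighborhoods.

\begin{lem}\label{lem:bump}
Let $\mF$ be acyclic on an affinoid open $U\subset X$. Let $\psi_0\le\psi_1$ be continuous functions on $[X]$ which are approximable on $U$ and agree outside a compact set $K\subset\intr U$. Put $\mQ=\mF_{\psi_1}/\mF_{\psi_0}$. Then $\mQ(X)=\mQ(U)$, and $H^q(X,\mF_{\psi_0})\to H^q(X,\mF_{\psi_1})$ is surjective for all $q>0$.
\end{lem}
\begin{pf}
The space $X$ is the union of the open sets $U$ and $\pi^{-1}([X]\setminus K)$, and $\mQ$ vanishes on the second. By the Mayer--Vietoris sequence, $H^q(X,\mQ)=H^q(U,\mQ)$ for all $q\ge0$. For $q>0$ this group is zero by Proposition \ref{prop:local}.
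\end{pf}

\section{Main Theorems}

\subsection{From plurisubharmonic functions to cohomology}
In the next two propositions $X$ is a quasi-compact good space with an atlas $U_1,\dots,U_m$, and $P$ is the cone of continuous functions on $[X]$ which are approximable on every $U_i$.

\begin{prop}\label{prop:vanishing}
Suppose that $P$ separates points, and let $\mF$ be a Banach sheaf which is acyclic on every $U_i$. Then $H^q(X,\mF)=0$ and $H^q(X,\mF_\psi)=0$ for all $q>0$ and $\psi\in P$.
\end{prop}
\begin{pf}
Fix $q>0$. We first lower the weight. Choose compact sets $K_i\subset\intr U_i$ covering $[X]$. By Lemma \ref{lem:SW} there are $\theta_i\in P-P$ with values in $[0,1]$, equal to $1$ on $K_i$ and with compact support in $\intr U_i$. Put $\chi_0=0$ and $\chi_i=\max(\chi_{i-1},\theta_i)$, so that $\chi_m=1$. Choose $\varphi\in P$ with $\varphi\le0$ and $\varphi+\chi_i\in P$ for all $i$. For $\delta>0$ and $a\in\mathbb R$, the functions
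\[
\psi+a+\delta(\varphi+\chi_i),\qquad i=0,\dots,m,
\]
lie in $P$, and Lemma \ref{lem:bump} applies to each consecutive pair. Hence the map $H^q(X,\mF_{\psi+\delta\varphi+a})\to H^q(X,\mF_{\psi+\delta\varphi+a+\delta})$ is surjective. As $\delta$ decreases to $0$, the functions $\psi+\delta\varphi$ increase to $\psi$. By Lemma \ref{lem:growth}(4) we may replace $\psi$ by one of them. Composing at least $1/\delta$ of the surjections above, we then know that
\begin{equation}\label{eqn:onto}
H^q(X,\mF_{\psi+a-1})\longrightarrow H^q(X,\mF_{\psi+a})\quad\text{is surjective for all }a\in\mathbb R .
\end{equation}

Next we turn \eqref{eqn:onto} into an estimate. Write $C^\bullet$ for \v{C}ech cochains of the atlas, $\partial$ for the differential, and $U_I$ for the intersections. By Proposition \ref{prop:local} and Leray's theorem, $C^\bullet$ computes the cohomology of $\mF$ and of each $\mF_{\psi+a}$. Let $0<\epsilon<1/4$. Cover $X$ by finitely many quasi-compact opens $V_l$ such that $a_l\le\psi\le a_l+\epsilon$ on $[V_l]$, for suitable constants $a_l$. For each $n$, the formula
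\[
\|c\|_n=\max_{I,l}\ e^{-na_l}\|c_I\|_{U_I\cap V_l}
\]
gives a norm defining the Banach topology on each term of $C^\bullet(\mF)$. For a sequence $c=(c_n)$ of cochains put $\gamma(c)=\limsup\frac1n\log\|c_n\|_n$. By Lemma \ref{lem:growth}(1),
\begin{equation}\label{eqn:compare}
\gamma(c)<a\quad\Longrightarrow\quad c\in C^\bullet(\mF_{\psi+a})\quad\Longrightarrow\quad\gamma(c)<a+\epsilon .
\end{equation}
We claim that for all large $n$, every cocycle $z\in C^q(\mF)$ can be written as
\begin{equation}\label{eqn:half}
z=\partial b+z'\qquad\text{with}\qquad\|b\|_n\le e^{3\epsilon n}\|z\|_n,\quad\|z'\|_n\le\tfrac12\|z\|_n .
\end{equation}
If not, there is a counterexample $z_n$ for infinitely many $n$. Scale it so that $|\varpi|\le\|z_n\|_n\le1$, and put $z_n=0$ for the other $n$. By \eqref{eqn:compare}, the sequence $(z_n)$ is a cocycle of $\mF_{\psi+\epsilon}$. By \eqref{eqn:onto} we can write $z_n=\partial b_n+z'_n$ with $(b_n)\in C^{q-1}(\mF_{\psi+\epsilon})$ and $(z'_n)\in C^q(\mF_{\psi+\epsilon-1})$. Then $\gamma((b_n))<2\epsilon$ and $\gamma((z'_n))<2\epsilon-1<0$. So $z_n$ does satisfy \eqref{eqn:half} for large $n$. This contradiction proves the claim.

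The cochain $z'$ in \eqref{eqn:half} is again a cocycle. Keeping $n$ fixed, we iterate and sum the resulting series. We find that for all large $n$, every cocycle $z$ satisfies
\begin{equation}\label{eqn:estimate}
z=\partial b\qquad\text{for some }b\text{ with}\qquad\|b\|_n\le e^{3\epsilon n}\|z\|_n .
\end{equation}
In particular $H^q(X,\mF)=0$.

Finally, let $(z_n)$ be a cocycle of $\mF_\psi$. By Lemma \ref{lem:growth}(4) it lies in $C^q(\mF_{\psi-4\epsilon})$ for some $\epsilon\in(0,1/4)$. For the norms attached to this $\epsilon$ we have $\gamma((z_n))<-3\epsilon$. Choose $b_n$ with $\partial b_n=z_n$, subject to \eqref{eqn:estimate} when $n$ is large. Then $\gamma((b_n))<0$, so $(b_n)\in C^{q-1}(\mF_\psi)$.
\end{pf}

\begin{prop}\label{prop:peak}
If $P$ separates points, then every $\psi\in P$ is approximable on $X$.
\end{prop}
\begin{pf}
Fix $\epsilon>0$ and $x\in[X]$, say $x\in\intr U_i$. Choose $\theta\in P-P$ with values in $[0,1]$, with $\theta(x)=1$ and with compact support in $\intr U_i$. Choose $\varphi\in P$ with $\varphi+\theta\in P$. For small $\delta>0$, the functions $\psi_0=\psi+\delta\varphi$ and $\psi_1=\psi_0+\delta\theta$ lie in $P$ and satisfy
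\[
\psi-\epsilon<\psi_0\le\psi_1<\psi+\epsilon .
\]
There is a Fubini--Study function on $U_i$ lying strictly between $\psi_1-\delta$ and $\psi_1$. Taking the term which is largest at $x$, we obtain $d\ge1$ and $g\in\mO(U_i)$ with
\[
\log|g|<d\psi_1\ \text{ on }[U_i],\qquad\log|g(x)|>d\psi_0(x).
\]
By Lemma \ref{lem:growth}(2), $(g^n)$ is a section of $\mO_{d\psi_1}$ over $U_i$. Its class modulo $\mO_{d\psi_0}$ extends to $X$ by Lemma \ref{lem:bump}. Since $H^1(X,\mO_{d\psi_0})=0$ by Proposition \ref{prop:vanishing}, there is $(s_n)\in\mO_{d\psi_1}(X)$ with $(s_n-g^n)\in\mO_{d\psi_0}(U_i)$. For large $n$, Lemma \ref{lem:growth}(3) gives $|s_n|<e^{nd\psi_1}$ on $[X]$ and $|(s_n-g^n)(x)|<|g(x)|^n$.

Thus $\frac1{nd}\log|s_n|$ is less than $\psi+\epsilon$ everywhere, and greater than $\psi-\epsilon$ at $x$, hence near $x$. By compactness, the maximum of finitely many such functions is within $\epsilon$ of $\psi$. Raising the sections to suitable powers exhibits this maximum as a Fubini--Study function.
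\end{pf}

\begin{thm}\label{thm:B}
Let $X$ be a quasi-compact good space such that $\PSH(X)$ separates the points of $[X]$, for example an affinoid space.
\begin{enumerate}
\item Every plurisubharmonic function is a uniform limit of Fubini--Study functions on $X$.
\item $H^q(X,\mF)=0$ for every locally acyclic Banach sheaf $\mF$ and all $q>0$.
\end{enumerate}
\end{thm}
\begin{pf}
Suppose first that $X$ is affinoid and $\psi\in\PSH(X)$. By Lemma \ref{lem:top}(3) there is an atlas whose cone $P$ contains $\psi$. This cone also contains the Fubini--Study functions of $X$, which separate points. By Proposition \ref{prop:peak}, $\psi$ is approximable on $X$.

For general $X$ it follows that $P=\PSH(X)$ for every atlas. So (1) is Proposition \ref{prop:peak}. For (2), apply Proposition \ref{prop:vanishing} to an atlas on whose members $\mF$ is acyclic.
\end{pf}

\subsection{From cohomology to Banach algebras}
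If $X$ is quasi-compact and quasi-separated, then $A=\mO(X)$ is a Banach algebra and there is a canonical map $u:X\to\Spa(A,\mO^+(X))$.

\begin{defn}
Such a space $X$ is \emph{affine} if $A$ is sheafy, $u$ induces a homeomorphism $[X]\to\mM(A)$, and $\mO(V)\to\mO(u^{-1}V)$ is an isomorphism for every rational subset $V$.
\end{defn}

\begin{thm}\label{thm:Levi}
For a quasi-compact good space $X$ the following are equivalent:
\begin{enumerate}
\item $X$ is affine;
\item $\mO(X)$ separates the points of $[X]$;
\item $\PSH(X)$ separates the points of $[X]$;
\item a connected subset of $[X]$ on which all plurisubharmonic functions are constant has at most one point.
\end{enumerate}
If they hold and $\mF$ is quasi-coherent, then $\mF(X)$ is a sheafy $A$-module, and
\begin{equation}\label{eqn:A}
\mF(X)\wotimes_A\mO(V)\cong\mF(u^{-1}V)\qquad\text{for every rational subset }V .
\end{equation}
\end{thm}
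\begin{pf}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4) are clear.

Assume (4). Let $Z$ be a fiber of the evaluation map $\Phi:[X]\to\mathbb R^{\PSH(X)}$, and suppose that it contains two points $x\ne x'$. Since $Z$ is compact and totally disconnected, there are disjoint open sets $\Omega\ni x$ and $\Omega'\ni x'$ of $[X]$ which cover $Z$. Apply Lemma \ref{lem:SW} on $\Phi([X])$. We get $\theta$ and $\varphi$ such that $\varphi$ and $\varphi+\theta$ are plurisubharmonic, $\theta=1$ on $Z$, and $\theta=0$ near the complement of $\Omega\cup\Omega'$. The function equal to $\varphi+\theta$ on $\Omega$ and to $\varphi$ elsewhere agrees locally with one of these two, so it is plurisubharmonic. It separates $x$ from $x'$, a contradiction. So (3) holds.

Assume (3). Let $\mF$ be quasi-coherent, $M=\mF(X)$ and $f\in A$. Let $X'\subset X$ be the open subspace $\{|f|\le1\}$. Choose an atlas on whose members $\mF$ is a module. By Lemma \ref{lem:Koszul}, its \v{C}ech complex fits into an exact sequence
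\[
0\to C^\bullet(\mF)\{T\}\xrightarrow{T-f}C^\bullet(\mF)\{T\}\to C^\bullet(\{U_i\cap X'\},\mF)\to0 .
\]
By Theorem \ref{thm:B}(2) and Remark \ref{rem:exact}, $C^\bullet(\mF)\{T\}$ is a resolution of $M\{T\}$. Taking cohomology gives $\mF(X')=M\{T\}/(T-f)=M\{f\}$. In the same way, the sections of $\mF$ over $\{|f|\ge1\}$ are $M\{f^{-1}\}$. This applies in particular to $\mF=\mO$. Both subspaces are again quasi-compact and good and satisfy (3), so we can iterate.

Let $V=\{|f_1|,\dots,|f_r|\le|g|\}$ be a rational subset. As $f_1,\dots,f_r,g$ generate the unit ideal, there is $c\in k^\times$ with $|c|\le|g|$ on $V$. So $V$ is obtained by imposing first $|g/c|\ge1$ and then the conditions $|f_i/g|\le1$ one at a time. This proves \eqref{eqn:A}, and also $\mO(V)\cong\mO(u^{-1}V)$. Since $u_*\mF$ and $u_*\mO$ are sheaves, $M$ and $A$ are sheafy.

The map $[X]\to\mM(A)$ is injective by Theorem \ref{thm:B}(1), and its image is compact. If a point lay outside the image, Lemma \ref{lem:top}(1) would give a non-empty rational subset $V$ with $u^{-1}V$ empty. Then $\mO(V)=0$, which is impossible. So the map is a homeomorphism and (1) holds.
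\end{pf}

For example, every quasi-compact good open subspace of an affinoid space is affine.

A morphism $Y\to X$ \emph{satisfies the valuative criterion} if it has the right lifting property with respect to $\Spa(K,K^\circ)\to\Spa(K,K^+)$, for all complete non-Archimedean fields $K$ over $k$ and open bounded valuation subrings $K^+\supset k^\circ$. This condition supplies any missing points of higher rank.

\begin{lem}\label{lem:valuative}
Let $X$ be good and affine. If some morphism $X\to\Spa(R,R^+)$ satisfies the valuative criterion, then $X$ is affinoid.
\end{lem}
\begin{pf}
Let $A^+$ be the smallest ring of integral elements of $A=\mO(X)$ containing the image of $R^+$, and consider $v:X\to\Spa(A,A^+)$. Since $[X]=\mM(A)$, Lemma \ref{lem:top}(1) lets us cover the target by rational subsets $V=\Spa(B,B^+)$ such that $v^{-1}V$ lies in an affinoid open of $X$. Then $v^{-1}V$ is rational in that open, and as $X$ is affine it equals $\Spa(B,B')$ for some $B'\supset B^+$.

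A point of $V$ is given by a morphism $\Spa(K,K^+)\to V$, whose restriction to $\Spa(K,K^\circ)$ lifts to $v^{-1}V$. The valuative criterion extends this lift to $\Spa(K,K^+)\to X$. Its composite with $v$ is the original morphism, because both come from the same map $A\to K$. So $\Spa(B,B')\to\Spa(B,B^+)$ is surjective. A ring of integral elements consists of the functions bounded by $1$ at all points of the spectrum. Hence $B'=B^+$ and $v$ is an isomorphism.
\end{pf}

\subsection{Descent in the Berkovich topology}
A Banach $A$-module is projective if it is a direct summand of some $c_0(I,A)$. Over a sheafy algebra, such modules are sheafy by Remark \ref{rem:exact}.

\begin{thm}\label{thm:descent}
Let $A$ be a sheafy Banach algebra and $X=\Spa(A,A^+)$.
\begin{enumerate}
\item The functor $M\mapsto\widetilde M$ is an equivalence from sheafy Banach $A$-modules to quasi-coherent sheaves on $X$, with bounded linear maps as morphisms.
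\item A sheafy module $M$ is projective if and only if every point of $\mM(A)$ has a rational wide neighborhood $U$ such that $\widetilde M(U)$ is projective over $\mO(U)$.
\end{enumerate}
\end{thm}
\begin{pf}
By \eqref{eqn:A}, taking global sections is a quasi-inverse in (1).

In (2), projectivity is clearly preserved by localization. For the converse, choose a bounded surjection $c_0(I,A)\to M$. Put $\mE=c_0(I,\mO)$ and let $\mN$ be the kernel of $\mE\to\widetilde M$. Completed tensor products preserve surjections, so this map splits over each $U$ as in the statement. The spaces of bounded maps $\mH(V)=\Hom_A(M,\mN(V))$ form a Banach sheaf. If $\widetilde M(U)$ is a summand of $c_0(J,\mO(U))$, then for rational $V\subset U$ the space
\[
\mH(V)=\Hom_{\mO(U)}(\widetilde M(U),\mN(V))
\]
is a direct summand of $\ell^\infty(J,c_0(I,\mO(V)))$, functorially in $V$. So $\mH$ is locally acyclic. The bounded $A$-linear lifts $M\to\mE(V)$ of the maps $M\to\widetilde M(V)$ form a torsor under $\mH$. By Theorem \ref{thm:B}(2) it has a global section, and this splits $c_0(I,A)\to M$.
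\end{pf}

Now let $A$ be a $k$-affinoid algebra in the sense of Berkovich, not necessarily strict. The category $\ttMod^{RR}(A)$ of \cite{BK} consists of the Banach modules $M$ such that $M\wotimes^{\mathbb L}_AA_W\cong M\wotimes_AA_W$ for all affinoid domains $W$. These modules are preserved by restriction of scalars and by localization to affinoid domains \cite[Lemma 4.48]{BK}. Their augmented \v{C}ech complexes for finite affinoid covers are strictly exact \cite[Remark 5.35]{BK}.

\begin{thm}\label{thm:RR}
Let $V_1,\dots,V_m$ be affinoid domains whose topological interiors cover $\mM(A)$. Then $\ttMod^{RR}(A)$ is equivalent to the category of families $M_i\in\ttMod^{RR}(A_{V_i})$ equipped with isomorphisms over the $V_i\cap V_j$ satisfying the cocycle condition.
\end{thm}
\begin{pf}
Exactness of \v{C}ech complexes gives full faithfulness. It also shows that a descent datum defines a sheaf $W\mapsto M(W)$ of Banach modules on affinoid domains, with $M(W)=M_i\wotimes_{A_{V_i}}A_W$ for $W\subset V_i$. Let $M$ be its module of global sections. It suffices to prove that
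\begin{equation}\label{eqn:RR}
M\wotimes_A^{\mathbb L}A_W\cong M(W)
\end{equation}
for all $W$, since a derived tensor product which is a Banach module in degree zero agrees with the underived one.

The rule $U\mapsto M([U])$ on rational subsets defines a quasi-coherent sheaf on $\Spa(A,A^\circ)$. Choose an atlas of rational subsets $U_a$ such that each $[U_a]$ lies in some $V_i$. By Theorem \ref{thm:B}(2), its \v{C}ech complex $C^\bullet$ is a resolution of $M$.

Let $W$ be $\{|f|\le r\}$ or $\{|f|\ge r^{-1}\}$, with $r>0$ real. Then $A_W$ is resolved by multiplication by $\ell=T-f$, respectively $\ell=1-fT$, on $A\{T/r\}$ \cite[proof of Lemma 5.13]{BK}. The terms of $C^\bullet$ lie in $\ttMod^{RR}(A)$, so
\[
0\to C^\bullet\{T/r\}\xrightarrow{\ \ell\ }C^\bullet\{T/r\}\to C^\bullet\wotimes_AA_W\to0
\]
is exact. The last term is a \v{C}ech complex of our sheaf over $W$. Taking cohomology shows that $\ell$ is injective on $M\{T/r\}$ with cokernel $M(W)$, which is \eqref{eqn:RR}. The descent datum restricts to one of the same kind on $W$. By iteration, \eqref{eqn:RR} holds for all rational domains.

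By the Gerritzen--Grauert theorem, an arbitrary $W$ is a finite union of rational domains $W_l$. By Tate acyclicity, $A_W$ is quasi-isomorphic to the alternating \v{C}ech complex of this cover. So $M\wotimes^{\mathbb L}_AA_W$ is represented by
\[
\textstyle\prod_lM(W_l)\to\prod_{l<l'}M(W_l\cap W_{l'})\to\cdots,
\]
beginning in degree zero. A derived tensor product of modules is strictly exact in positive degrees. Hence this complex is quasi-isomorphic to the kernel $M(W)$ of its first map.
\end{pf}

\begin{thm}\label{thm:morphisms}
Let $h:Y\to X$ be a morphism of adic spaces with $X$ good. Suppose that every point of $[X]$ has an affinoid wide neighborhood with affinoid preimage. Then $h^{-1}(S)$ is good and affine for every affinoid open $S\subset X$. If $h$ satisfies the valuative criterion, then $h^{-1}(S)$ is affinoid.
\end{thm}
\begin{pf}
By Lemma \ref{lem:top}(2) we may assume that $X=S$ and that the given neighborhoods $V$ are rational in $X$. Then $Y$ is quasi-compact and good, and $h_*\mO_Y$ is quasi-coherent. Put $B=\mO(Y)$. By \eqref{eqn:A} we have $\mO(h^{-1}V)=B\wotimes_{\mO(X)}\mO(V)$, so a localization $B[1/g]$ has dense image in this ring. Two points of $[Y]$ which define the same seminorm on $B$ have the same image in $[X]$. They therefore lie in a common $h^{-1}V$, and by density they coincide. So $B$ separates points. Now apply Theorem \ref{thm:Levi} and Lemma \ref{lem:valuative}.
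\end{pf}

\subsection{Perfectoid spaces}
In this subsection $k$ is a perfectoid field. We use the following results of \cite{S1}.
\begin{enumerate}
\item[(P1)] Tilting is an equivalence between perfectoid algebras, and between perfectoid spaces, over $k$ and over $k^\flat$. It preserves underlying topological spaces, affinoid perfectoid opens and their rational subsets, and it commutes with taking rings of functions on these (Theorems 5.2 and 6.3, Proposition 6.17).
\item[(P2)] For a perfectoid algebra $R$ and $g\in R^\flat$ we have $|g|=|g^\sharp|$. For $f\in R$ and $c\in k^\times$ with $|c|\le 1$ there is $g\in R^\flat$ with $\max(|f|,|c|)=\max(|g^\sharp|,|c|)$ at all points (Corollary 6.7(i)).
\item[(P3)] A uniform Banach $k^\flat$-algebra is perfectoid if and only if it is perfect (Proposition 5.9).
\end{enumerate}

\begin{thm}\label{thm:perfectoid}
Let $X$ be a quasi-compact and quasi-separated perfectoid space over $k$ in which every point of $[X]$ has an affinoid perfectoid wide neighborhood. If $\PSH(X)$ separates points, then $X$ and $X^\flat$ are affine, and $\mO(X)$ is a perfectoid algebra with tilt $\mO(X^\flat)$.
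\end{thm}
\begin{pf}
Both $X$ and $X^\flat$ are good. Let $U$ be affinoid perfectoid, and let $f_0,\dots,f_s\in\mO(U)$ have no common zero. Applying (P2) with $|c|<\min_{[U]}\max_j|f_j|$ gives $g_j\in\mO(U^\flat)$ with $\max_j|f_j|=\max_j|g_j|$. Together with $|g|=|g^\sharp|$, this shows that $U$ and $U^\flat$ have the same Fubini--Study functions. By Lemma \ref{lem:top}(1), plurisubharmonicity can be tested on affinoid perfectoid wide neighborhoods. Hence $\PSH(X)=\PSH(X^\flat)$, and both spaces are affine by Theorem \ref{thm:Levi}.

The algebra $B=\mO(X^\flat)$ is the equalizer of two maps between finite products of perfect uniform algebras. So it is perfect and uniform, and by (P3) it is perfectoid. By (P1), the morphism $X^\flat\to\Spa(B,B^+)$ with $B^+=\mO^+(X^\flat)$ is the tilt of a morphism $w:X\to\Spa(B^\sharp,B^{\sharp+})$, where $B^\sharp$ is the untilt of $B$.

The map $w$ is a homeomorphism on Berkovich spaces. So its target has a finite cover by rational subsets $V_i$ whose preimages lie in affinoid perfectoid opens, and are therefore affinoid perfectoid. For each intersection $V_I$, the tilt of $\mO(V_I)\to\mO(w^{-1}V_I)$ is an isomorphism, because $X^\flat$ is affine. Hence this map is itself an isomorphism. The sheaf property now gives $B^\sharp=\mO(X)$.
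\end{pf}

\begin{cor}\label{cor:perfectoid}
A sheafy Banach $k$-algebra $A$ is perfectoid if and only if every point of $\mM(A)$ has a rational wide neighborhood in $\Spa(A,A^+)$ whose ring of functions is perfectoid.
\end{cor}
\begin{pf}
Necessity is trivial. For sufficiency apply Theorem \ref{thm:perfectoid} to $\Spa(A,A^+)$.
\end{pf}

Let $k$ be the completion of $\mathbb Q_p(\mu_{p^\infty})$. Let $\mathcal X^*$ be the minimal compactification of the Siegel modular variety of genus $g$ at infinite level at $p$, and let $\Fl$ be the Grassmannian of Lagrangian subspaces of $\mathbb Q_p^{2g}$. We use the following facts from \cite[Theorems 3.1.2 and 3.3.18]{S3}. The space $\mathcal X^*$ is perfectoid over $k$, and is the limit of the projective varieties at finite level. It carries a $\GSp_{2g}(\mathbb Q_p)$-equivariant map $\pi_{HT}:\mathcal X^*\to\Fl$. The set $D\subset\Fl$ of graphs of symmetric matrices with entries of absolute value at most $1$ has affinoid perfectoid preimage, and its translates under $\GSp_{2g}(\mathbb Z_p)$ cover $\Fl$.

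\begin{cor}\label{cor:HT}
The preimage in $\mathcal X^*$ of every affinoid open subset of $\Fl_k$ is affinoid perfectoid.
\end{cor}
\begin{pf}
A diagonal element of $\GSp_{2g}(\mathbb Q_p)$ carries $D$ to the polydisc $D'$ of radius $|p|^{-1}$, and $D'_k$ is a wide neighborhood of every point of $[D_k]$. By equivariance, every point of $[\Fl_k]$ has an affinoid wide neighborhood with affinoid perfectoid preimage. The map $\mathcal X^*\to\Fl_k$ satisfies the valuative criterion, because the varieties at finite level are proper and $\Fl_k$ is separated. By Theorem \ref{thm:morphisms}, the preimage of an affinoid open is affinoid. By Lemma \ref{lem:top}(2), its points have affinoid perfectoid wide neighborhoods in it. Its ring is therefore perfectoid by Theorem \ref{thm:perfectoid}.
\end{pf}

\subsection{Stein spaces}
The field $k$ is again arbitrary. An \emph{exhaustion} is a function $\rho$ on $[X]$ whose sublevel sets $\{\rho\le c\}$ are compact. The following definition is modelled on those of \cite{Ki,MP}.

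\begin{defn}
A good space $X$ is \emph{Stein} if it has good affine open subspaces $W_1\subset W_2\subset\cdots$ such that the sets $\intr W_n$ cover $[X]$, and $W_n$ is cut out in $W_{n+1}$ by finitely many conditions $|g|\le1$ with $g\in\mO(W_{n+1})$.
\end{defn}

The next lemma glues local approximations by taking maxima, as in Richberg's theorem \cite{Ri}.

\begin{lem}\label{lem:Richberg}
Let $X$ be good, suppose that $\PSH(X)$ separates points, and let $\rho$ be a plurisubharmonic exhaustion. Then each set $\pi^{-1}\{\rho\le c\}$ lies in a good affine open subspace.
\end{lem}
\begin{pf}
We may assume $c=-1$. Choose finitely many affinoid opens $U_i$ and compact sets $K_i\subset L_i\subset\intr U_i$, where $L_i$ is a neighborhood of $K_i$ and the $K_i$ cover $\{\rho\le1\}$. Apply Lemma \ref{lem:SW} to the restrictions of $\PSH(X)$ to $C=\bigcup[U_i]$. We get $\varphi\in\PSH(X)$ and functions $\theta_i:C\to[0,1]$, equal to $1$ on $K_i$ and to $0$ outside $L_i$, such that each $\varphi+\theta_i$ is the restriction of a plurisubharmonic function. Take $\delta>0$ with $\delta(2+\sup_C|\varphi|)<1$ and put $\rho'=\rho+\delta\varphi$. By Theorem \ref{thm:B}(1) there are Fubini--Study functions $\sigma_i=\frac1{d_i}\log\max_j|g_{ij}|$ on $U_i$ with
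\[
|\sigma_i-\rho'-\delta\theta_i|<\delta/3,\qquad\text{and hence}\qquad|\sigma_i-\rho|<1 .
\]
Let $Y$ be the set of $y\in X$ such that $\rho(\pi(y))\le1$, and $|g_{ij}(y)|\le1$ whenever $\pi(y)\in\intr U_i$. It contains $\pi^{-1}\{\rho\le-1\}$.

Let $x\in K_{i_0}$ and $I=\{i\mid x\in\intr U_i\}$. Choose an affinoid wide neighborhood $V$ of $x$ such that $[V]\subset\intr U_i$ for $i\in I$, $[V]\cap L_i=\emptyset$ for $i\notin I$, and $\theta_{i_0}>2/3$ on $[V]$. We claim that
\[
Y\cap V=\{y\in V\mid |g_{ij}(y)|\le1\text{ for all }i\in I\text{ and all }j\}.
\]
The left side is clearly contained in the right side. If $y$ lies in the right side, then $\sigma_{i_0}\le0$ at $\pi(y)$, so $\rho<1$ there. If moreover $i\notin I$ and $\pi(y)\in\intr U_i$, then $\sigma_i<\rho'+\delta/3<\sigma_{i_0}\le0$ at $\pi(y)$, so $|g_{ij}(y)|<1$. This proves the claim.

Thus $Y\cap V$ is an affinoid open. Finitely many of the sets $\intr V$ cover $\{\rho\le1\}$, so $Y$ is open, quasi-compact and good. It is affine by Theorem \ref{thm:Levi}.
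\end{pf}

\begin{thm}\label{thm:Stein}
A good space $X$ is Stein if and only if $\PSH(X)$ separates the points of $[X]$ and contains an exhaustion. In that case $H^q(X,\mF)=0$ for every quasi-coherent $\mF$ and all $q>0$.
\end{thm}
\begin{pf}
Suppose that $\PSH(X)$ separates points and contains an exhaustion $\rho$. By Lemma \ref{lem:Richberg} there are good affine opens $Y_n\supset\pi^{-1}\{\rho\le n+2\}$. By Theorem \ref{thm:B}(1) there is a Fubini--Study function $\frac1d\log\max_j|g_j|$ on $Y_n$ at distance less than $1/3$ from $\rho-n$. Let $W_n\subset Y_n$ be the set where all $|g_j|\le1$. It is good and affine, and
\[
\pi^{-1}\{\rho\le n-\tfrac13\}\subset W_n\subset\pi^{-1}\{\rho<n+\tfrac13\}.
\]
Hence $W_n\subset W_{n+1}\subset Y_n$, and $X$ is Stein.

Now let $X$ be Stein and $\mF$ quasi-coherent. By \eqref{eqn:A}, the maps $\mF(W_{n+1})\to\mF(W_n)$ have dense image. By the Mittag-Leffler theorem, $\varprojlim^1\mF(W_n)=0$ and $\mF(X)$ has dense image in each $\mF(W_n)$. Together with Theorem \ref{thm:B}(2), this gives the vanishing of cohomology.

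Density for $\mF=\mO$ shows that $\mO(X)$ separates points. It also shows that for $x\notin[W_n]$ there is $g\in\mO(X)$ with $|g|\le1$ on $[W_n]$ and $|g(x)|>1$. Indeed, $x\in[W_{l+1}]\setminus[W_l]$ for some $l\ge n$, and we approximate one of the functions defining $W_l$. Pass to a subsequence with $[W_n]\subset\intr W_{n+1}$. By compactness there are functions $\rho_n=a_n\log\max(1,|g_1|,\dots,|g_s|)$, with $a_n>0$ and $g_j\in\mO(X)$, which vanish on $[W_n]$ and are at least $n$ on $[W_{n+2}]\setminus\intr W_{n+1}$. The locally finite sum $\sum\rho_n$ is a plurisubharmonic exhaustion.
\end{pf}

\section{Limits of the results}

Goodness cannot be dropped from Theorem \ref{thm:Levi}. The union of $\{|T_1|=1\}$ and $\{|T_2|=1\}$ in the closed bidisc \cite[Example 9.1.2]{SW} is holomorphically separable, but $T_1^{-1}T_2^{-1}$ defines a non-zero class in $H^1(\mO)$. The following variant of Gabber's example shows that Theorems \ref{thm:B}, \ref{thm:descent} and \ref{thm:RR} can fail when a cover is wide at all points but one.

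\begin{example}
Let $X$ be the disc $|T|\le|\varpi|^{-1}$, covered by $X_+=\{|T|\le1\}$ and $X_-=\{|T|\ge1\}$. Glue the sheaves $c_0(\mathbb N,\mO)$ on these two sets by the automorphism $(b_n)\mapsto(T^{-n}b_n)$ over the circle $|T|=1$. For the resulting sheaf, $H^1$ is the cokernel of the map
\[
c_0(\mathbb N,\mO(X_+))\oplus c_0(\mathbb N,\mO(X_-))\to c_0(\mathbb N,\mO(X_+\cap X_-))
\]
sending $(a,b)$ to $(a_n-T^{-n}b_n)$. Suppose that $(\varpi^nT^{-1})$ is in the image. Then the coefficient of $T^{n-1}$ in $b_n$ is $-\varpi^n$, so $\|b_n\|_{X_-}\ge|\varpi|$ for all $n$. This contradicts $b_n\to0$. So $H^1\ne0$.
\end{example}

Our proof of Corollary \ref{cor:perfectoid} also uses wideness, through Lemma \ref{lem:bump}. It says nothing about the question of \cite{BV} for arbitrary rational covers. We have used the open mapping theorem throughout, so trivially valued ground fields, which are allowed in \cite{BK}, are not covered.

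\appendix
\section{Wide neighborhoods}\label{app}

We prove Lemma \ref{lem:top}. Recall that a rational subset of a rational subset is rational, and that rational subsets pull back to rational subsets along morphisms of affinoid spaces over $k$ \cite[\S1]{Hu}. The argument for (2) is in the spirit of Temkin's reduction of germs \cite{Te}.

\medskip
\begin{pf}
(1) Put $A=\mO(U)$. Replacing functions by their powers and scaling, we see that the sets $\{|f_i|<1,\ |g_j|>1\}$, for finitely many $f_i,g_j\in A$, form a basis of the topology of $\mM(A)$. We can choose one which contains $x$ and is such that the set given by the corresponding weak inequalities lies in $\Omega$. Let $V\subset U$ be the rational subset given by the weak inequalities. It contains the preimage of the open set $\intr U\cap\{|f_i|<1,\ |g_j|>1\}$, so it is a wide neighborhood of $x$.

(2) Let $K$ be the completed residue field at $x$. The fiber $\pi^{-1}(x)$ lies in $U$, so its points are determined by their valuation rings in $K$. Those in $Z=\pi^{-1}(x)\cap S$ are the ones whose valuation ring contains the image of $\mO^+(S)$. The image in $K$ of an element $a\in\mO^+(S)$ differs from a fraction $f/g$, with $f,g\in A$ and $g(x)\ne0$, by an element of absolute value less than $1$. On the fiber, the condition $|a|\le1$ is thus the trace of the rational subset $\{|f|\le|g|,\ |c|\le|g|\}$, where $c\in k^\times$ and $|c|<|g(x)|$. By (1), the fiber itself is an intersection of rational subsets of $U$. Hence so is $Z$.

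The constructible topology of $U$ is compact, so a finite subfamily already has intersection $W\subset S$. The set $S\setminus W$ is quasi-compact, so its image in $[S]$ is closed, and this image does not contain $x$. Thus $W$ is a wide neighborhood of $x$ in $S$. By (1), applied in $S$, it contains a wide neighborhood $V$ which is rational in $S$. Then $V$ is rational in $W$, and hence in $U$.

(3) Choose $U_1,\dots,U_m$ among the given neighborhoods, and compact sets $K_i\subset\intr U_i$ covering $[X]$. By (2) and (1), each $x$ has a wide neighborhood $W_x$ which is rational in every $U_i$ with $x\in K_i$, and such that $[W_x]$ meets no other $K_i$. If $W_x\cap W_{x'}$ is not empty, it contains a rank one point, which lies in some $K_i$. Then $x,x'\in K_i$. So $W_x$ and $W_{x'}$ are both rational in $U_i$, and their intersection is rational in each of them. Finitely many of the $W_x$ form the required atlas.
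\end{pf}

\begin{thebibliography}{GJR}

\bibitem[AG]{AG} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962).

\bibitem[AIP]{AIP} F. Andreatta, A. Iovita and V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).

\bibitem[BE]{BE} S. Boucksom and D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).

\bibitem[Ber]{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Bi]{Bi} T. Biesbrouck, \emph{An algebraic characterisation of non-Archimedean Stein spaces}, arXiv:2512.01871.

\bibitem[BK]{BK} O. Ben-Bassat and K. Kremnizer, \emph{Non-Archimedean analytic geometry as relative algebraic geometry}, Ann. Fac. Sci. Toulouse Math. 26 (2017); arXiv:1312.0338.

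\bibitem[BP]{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[BV]{BV} K. Buzzard and A. Verberkmoes, \emph{Stably uniform affinoids are sheafy}, J. Reine Angew. Math. 740 (2018).

\bibitem[CD]{CD} A. Chambert-Loir and A. Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.

\bibitem[Co]{Co} B. Conrad, \emph{Relative ampleness in rigid geometry}, Ann. Inst. Fourier 56 (2006).

\bibitem[Di]{Di} D. Dine, \emph{Quasi-coherent sheaves in the geometry of adic spaces}, arXiv:2611.39413.

\bibitem[FK]{FK} K. Fujiwara and F. Kato, \emph{Foundations of rigid geometry I}, Eur. Math. Soc., 2018.

\bibitem[GJR]{GJR} W. Gubler, P. Jell and J. Rabinoff, \emph{Forms on Berkovich spaces based on harmonic tropicalizations}, arXiv:2111.05741.

\bibitem[Gr1]{Gr1} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958).

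\bibitem[Gr2]{Gr2} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).

\bibitem[Hu]{Hu} R. Huber, \emph{A generalization of formal schemes and rigid analytic varieties}, Math. Z. 217 (1994).

\bibitem[Ki]{Ki} R. Kiehl, \emph{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).

\bibitem[KL]{KL} K. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).

\bibitem[Le]{Le} J. Leiterer, \emph{Banach coherent analytic Fr\'echet sheaves}, Math. Nachr. 85 (1978).

\bibitem[Li]{Li} Q. Liu, \emph{Sur les espaces de Stein quasi-compacts en g\'eom\'etrie rigide}, T\^ohoku Math. J. 42 (1990).

\bibitem[MP]{MP} M. Maculan and J. Poineau, \emph{Notions of Stein spaces in non-Archimedean geometry}, J. Algebraic Geom. 30 (2021).

\bibitem[Na]{Na} R. Narasimhan, \emph{The Levi problem for complex spaces II}, Math. Ann. 146 (1962).

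\bibitem[Ri]{Ri} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968).

\bibitem[S1]{S1} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[S2]{S2} P. Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, Int. Press, 2013.

\bibitem[S3]{S3} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[SW]{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton Univ. Press, 2020.

\bibitem[Te]{Te} M. Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. 318 (2000).

\bibitem[Xi]{Xi} M. Xia, \emph{On Liu morphisms in non-Archimedean geometry}, arXiv:2106.08032.

\end{thebibliography}

\end{document}
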